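# Deterministically Approximating Edit Distance in Time $n^{2-\Omega(1/\log\log n)}$

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm that approximates the edit distance between two arbitrary strings within a factor of $3+o(1)$ in time $n^{2-\Omega(1/\log\log n)}$. To our knowledge, no deterministic constant-factor approximation was known to save more than polylogarithmic factors over the quadratic-time dynamic program.

Randomized algorithms find similar substrings by sampling. We instead encode the similarity of two strings as a linear system in which the triangle inequality has a bilinear proof. This lets us discard dissimilar pairs in bulk, using least squares and rectangular matrix multiplication.

When one string is $(p,B)$-pseudorandom and $B\le n^{c/\log\log n}$ for a small constant $c$, the same method gives a deterministic $O(1/p)$-approximation in truly subquadratic time.

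## 1 Introduction

The edit distance $\mathrm{ed}(x,y)$ is the least number of single-letter insertions, deletions and substitutions that turn $x$ into $y$. Dynamic programming computes it in time $O(n^2)$. Logarithmic factors can be removed [MP80], but a polynomial improvement would refute the Strong Exponential Time Hypothesis [BI15].

Approximation has proved much easier. Chakraborty, Das, Goldenberg, Koucký and Saks [CDGKS18] obtained a constant factor in time $\tilde O(n^{12/7})$. Later work reached factor $3+o(1)$ in time $n^{1.6+o(1)}$ [GRS20], a constant factor in time $n^{1+\delta}$ [AN20], factor $3$ in time $\tilde O(n^{11/6})$ [Gor26], and factor $1+\varepsilon$ in time $n^2/2^{\log^{\Omega(1)}n}$ [MR26]. A recent preprint claims factor $1+\varepsilon$ in time $n^{1+o(1)}$ [Ope26].

All of these algorithms are randomized. A deterministic constant-factor approximation in truly subquadratic time is listed as an open problem in [Gor26]. The difficulty is that the algorithms sample pieces of the input, and an adversary who knows the sample can corrupt exactly those pieces at negligible cost. In fact, when edit costs come from a metric given by an oracle, randomization is necessary for subquadratic time [Gor26].

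**Our Contribution.** We show that with unit costs an almost polynomial factor can be saved without randomness.

**Theorem 1.1.** *There are a constant $c>0$ and a deterministic algorithm that, given strings $x$ and $y$ of total length $n$, finds at most $(3+1/\log n)\,\mathrm{ed}(x,y)$ edits transforming $x$ into $y$, in time $O(n^{2-c/\log\log n})$.*

The saving exceeds $2^{(\log n)^{a}}$ for every $a<1$. It is still smaller than every fixed power of $n$, so the theorem falls short of settling the open problem. The whole $\log\log n$ loss comes from the size of one linear system (Lemma 3.2).

**Relationship to the Pseudorandom Model.** Kuszmaul [Kus19] calls $x$ *$(p,B)$-pseudorandom* if any two disjoint $B$-letter substrings of $x$ are at edit distance at least $pB$. For such $x$ and arbitrary $y$, his algorithm uses random pivots to obtain an $O(1/p)$-approximation in time $\tilde O(nB)$. In this model our method is truly subquadratic.

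**Theorem 1.2.** *There are constants $c,\delta>0$ with the following property. Given $p$, an integer $B\le n^{c/\log\log n}$, a $(p,B)$-pseudorandom string $x$ and an arbitrary string $y$, a deterministic algorithm finds $O(\mathrm{ed}(x,y)/p)$ edits transforming $x$ into $y$ in time $O(n^{2-\delta})$.*

**Related Work.** For the longest common subsequence, deterministic truly subquadratic approximations would imply new circuit lower bounds [AB17, AR18]. Our arguments rely on the triangle inequality and do not apply to that problem.

Several of our ingredients have earlier sources.

- Comparing windows of the two strings through the triangle inequality goes back to [BEGHS18, CDGKS18].
- Our linear system is a span program [KW93], and its analysis is a search in the style of Karchmer and Wigderson [KW90].
- Eliminating one of two incompatible candidates by a local test appears in [Yan91, Ind01].
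- Rectangular matrix multiplication was used for similarity search in [Val15], and deterministically in [ACW20].
- Lemma 3.3 is a greedy form of Maurey's sampling argument [Pis81].
- Checking only the edges of a current shortest path is the lazy strategy of [BK00].

## 2 Technical Overview

Cut $y$ into blocks $v$ of length $w$, and consider windows $u$ of $x$ of comparable length. Computing all distances $\mathrm{ed}(u,v)$ takes about $n^2$ time. Our aim is to spend much less than $w^2$ on a typical pair.

**A linear system.** We express the statement $\mathrm{ed}(u,v)\le t$ by equations $L(u,v)z=0$ together with $z_0=1$. A solution records how an alignment splits recursively into halves. If two windows $u,u'$ are more than about $2t$ apart, their systems cannot both be solvable. We prove this by a bilinear identity whose coefficients *do not depend on $v$*. The system has size $(\log n)^{O(\log w)}$, which is a small power of $n$ when $w=n^{c/\log\log n}$.

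**Filtering.** Solving the system for every pair would be too slow. We therefore treat a large group of windows together, and require the equations to hold only on average against a few test functions on the group. This relaxation is a low-dimensional least-squares problem.

The tests are chosen from the coefficients of the bilinear identity, so the identity still applies to relaxed solutions. The least-squares solution yields a score for each window. Every window near $v$ has a low score, and almost all pairs of low-scoring windows are close to each other. All scores are obtained from rectangular matrix products, at polylogarithmic cost per pair.

**Lazy verification.** We optimistically assume that the surviving pairs are near, compute a best alignment, and check its pairs exactly. If a pair turns out to be at distance more than about $3t$, the triangle inequality rules out the windows within about $2t$ of its window. Since the survivors are mostly close to one another, such failures are rare.

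## 3 Edit Distance Between Arbitrary Strings

We work on a word RAM, with letters given as $O(\log n)$-bit integers, and assume that $n$ is sufficiently large. Logarithms are binary, and $\tilde O$ hides powers of $\log n$. We write $u_I$ for the substring of $u$ on an interval $I$.

We often use that $\mathrm{ed}(u_1u_2,v_1v_2)\le \mathrm{ed}(u_1,v_1)+\mathrm{ed}(u_2,v_2)$, and that for every split of one string some split of the other gives equality. We also use three deterministic algorithms.

- **Small distances** [LV88]. In time $\tilde O(n+k^2)$ one can decide whether $\mathrm{ed}(x,y)\le k$ and, if so, find an optimal alignment.
- **Rectangular products** [Cop82]; see also [Wil14]. An $N\times N^{0.1}$ matrix and an $N^{0.1}\times N$ matrix with $O(\log N)$-bit integer entries can be multiplied in time $N^2\log^{O(1)}N$.
- **Sparsification** [BSS12]. For a graph $N$ on $g$ vertices and $0<\zeta<1$, one can find in polynomial time a weighted subgraph $\Gamma$ with $O(g/\zeta^2)$ edges whose Laplacian satisfies $\Delta_N\preceq\Delta_\Gamma\preceq(1+\zeta)\Delta_N$.

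The parameters depend on a large constant integer $c_1$ and small constants $c_2,c_3>0$, chosen in this order. Let $\varepsilon=1/(3\lceil\log n\rceil)$. Let $S$ be the least power of $16$ that is at least $n^{c_2}$, and let $g=S^{c_1}$. Let $w$ be a power of two with
$$2\le w\le n^{c_3/\log\log n}.$$

A *query* is a string of length $w$. A *group* is a list of $g$ strings of a common length $\ell\le w^2$, in which repeated strings count as different elements. Given an integer threshold $0\le t\le w^2$, we say that

- $u$ is *near* the query $v$ if $\mathrm{ed}(u,v)\le t$;
- $u,u'$ are *far* if $\mathrm{ed}(u,u')>2(1+\varepsilon)t$.

We will reduce edit distance to the following problem.

> **The Filtering Problem.** Given a group $G$, a threshold $t$ and a list of queries, output for each query $v$ a set $C_v\subseteq G$ that contains every element near $v$ and contains at most $18g^2/S$ ordered far pairs.

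**Theorem 3.1.** *The Filtering Problem can be solved deterministically in time $O(\sqrt n)$, plus $\tilde O(g)$ per query.*

Subsection 3.1 constructs the linear system, and Subsection 3.2 uses it to prove Theorem 3.1. Subsection 3.3 gives the reduction and proves Theorem 1.1.

### 3.1 A Linear System for Edit Distance

**Lemma 3.2.** *Fix $w$, $\ell$ and $t$. For strings $u$ of length $\ell$ and $v$ of length $w$, there are $S\times S$ matrices $L(u,v)=L_1(u)+L_2(v)$, all three with entries in $\{0,\pm1\}$, with the following properties. Coordinates are indexed from $0$.*

1. *If $u$ is near $v$, then some $z\in\{0,1\}^S$ satisfies $z_0=1$ and $L(u,v)z=0$.*
2. *If $u,u'$ are far, there are $S\times S$ matrices $P,Q$ with entries in $\{0,\pm1\}$, depending on $(u,u')$ but not on $v$, such that*
$$z_0z'_0=(L(u,v)z)^{\mathsf T}Pz'+(L(u',v)z')^{\mathsf T}Qz \tag{1}$$
*for all $v$ and all $z,z'\in\mathbb R^S$.*

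*All these matrices can be computed in time $S^{O(1)}$.*

*Proof.* Put $H=\log w$, $\kappa=\lceil 8H/\varepsilon\rceil$ and $\rho=1+4/\kappa$. Then $\rho^H\le e^{\varepsilon/2}\le1+\varepsilon$.

**Construction.** A *claim* is a triple $\sigma=(I,J,\tau)$. Here $I$ is a dyadic interval of positions in $v$, $J=(a,b]$ is a possibly empty interval of positions in $u$, and $\tau\ge0$ is an integer. The claim has *height* $h$ if $|I|=2^h$. It is *true* if $\mathrm{ed}(v_I,u_J)\le\tau$. Each claim has a possibly empty list of *options*.

- Suppose $h\ge1$, and let $s=\max(1,\lfloor\tau/\kappa\rfloor)$. A *split option* is a triple $(d,\tau_1,\tau_2)$ in which $\tau_1,\tau_2$ are nonnegative multiples of $s$ and
$$d\in[a,b],\qquad d\equiv a \pmod s,\qquad |d-a-2^{h-1}|\le\tau+s,\qquad \tau_1+\tau_2\le\rho\tau .$$
Its two *children* are the claims $(I_1,(a,d],\tau_1)$ and $(I_2,(d,b],\tau_2)$, where $I_1,I_2$ are the halves of $I$.
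- Suppose $h=0$ and $I=\{i\}$. There is one *free option* if $\tau\ge\max(1,|J|)$. There is also a *match option* for each $j\in J$ if $\tau\ge|J|-1$.

Expanding the root claim $((0,w],(0,\ell],t)$ produces a tree that depends only on $w,\ell,t$. Equal triples at different places in the tree are different nodes.

The variables are $z_0$ and one variable $z_o$ for each option $o$. For a claim $\sigma$, write $z_\sigma$ for the variable of its parent option, or for $z_0$ if $\sigma$ is the root. For each claim we impose
$$e_\sigma(z):=z_\sigma-\sum_{o\text{ option of }\sigma}z_o=0 .$$
For each match option $o$ with positions $i,j$, and each bit position $\beta$, we impose
$$(\mathrm{bit}_\beta(u_j)-\mathrm{bit}_\beta(v_i))\,z_o=0 .$$
The terms $-\mathrm{bit}_\beta(v_i)$ form $L_2(v)$, and all other terms form $L_1(u)$.

Since $\tau/s<2\kappa$, a claim of positive height has $O(\kappa^3)$ options. A claim of height zero has at most $w^2+1$. As $\kappa=O(\log^2 n)$, the numbers of variables and equations are at most
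$$O(\kappa^3)^H\cdot O(w^2\log n)=2^{O(\log w\,\log\log n)}=n^{O(c_3)} .$$
For small $c_3$ this is at most $S$. We pad the matrices with zeros.

**Property 1.** Consider a true claim of height $h\ge1$. There is a position $d^*\in[a,b]$ at which the distance splits into costs $k_1,k_2$ with $k_1+k_2\le\tau$. Comparing lengths gives $|d^*-a-2^{h-1}|\le\tau$.

Round $d^*$ down to a position $d\equiv a\pmod s$. This raises each cost by at most $s-1$. Then round the two costs up to multiples $\tau_1,\tau_2$ of $s$. We obtain
$$\tau_1+\tau_2\le\tau+4(s-1)\le\rho\tau .$$
So the claim has a split option with two true children.

A true claim of height zero that has no free option must have $J\neq\emptyset$ and $\tau=|J|-1$. The letter $v_i$ then occurs in $u_J$, so some match option has $u_j=v_i$.

Starting from the root, choose such options recursively. Set $z_0$ and the chosen variables to $1$, and all others to $0$. Every equation holds.

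**Property 2.** Consider claims $\sigma=(I,J,\tau)$ and $\sigma'=(I,J',\tau')$ with the same interval $I$, of height $h$. Call the pair *inconsistent* if
$$\mathrm{ed}(u_J,u'_{J'})>\rho^h(\tau+\tau').$$
This notion does not involve $v$. Since $u,u'$ are far, the pair consisting of the root and the root is inconsistent.

For any pair of claims we have
$$z_\sigma z'_{\sigma'}=e_\sigma(z)\,z'_{\sigma'}+e_{\sigma'}(z')\sum_o z_o+\sum_{o,o'}z_oz'_{o'}, \tag{2}$$
where $o$ and $o'$ range over the options of $\sigma$ and $\sigma'$. The first two terms have the form required in (1). Suppose the pair is inconsistent, and consider a product $z_oz'_{o'}$.

If $h\ge1$, then the two left children or the two right children of $o,o'$ form an inconsistent pair. Otherwise subadditivity would give
$$\mathrm{ed}(u_J,u'_{J'})\le\rho^{h-1}(\tau_1+\tau_1'+\tau_2+\tau_2')\le\rho^h(\tau+\tau').$$
Choose one such pair. Its two variables are $z_o$ and $z'_{o'}$, so we may expand their product by (2) again.

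If $h=0$, then $\tau\ge|J|-1$ and $\tau'\ge|J'|-1$, because both claims have options. If either option were free, we would have $\mathrm{ed}(u_J,u'_{J'})\le\max(|J|,|J'|)\le\tau+\tau'$. So both are match options, at positions $j$ and $j'$. If $u_j=u'_{j'}$, the distance would be at most $(|J|-1)+(|J'|-1)\le\tau+\tau'$. So there is a bit $\beta$ for which $\chi=\mathrm{bit}_\beta(u_j)-\mathrm{bit}_\beta(u'_{j'})$ equals $\pm1$. Then
$$z_oz'_{o'}=\chi\big[(\mathrm{bit}_\beta(u_j)-\mathrm{bit}_\beta(v_i))z_o\big]z'_{o'}-\chi\big[(\mathrm{bit}_\beta(u'_{j'})-\mathrm{bit}_\beta(v_i))z'_{o'}\big]z_o ,$$
which again has the required form.

Expanding $z_0z_0'$ in this way proves (1), and none of our choices depended on $v$. Each pair of claims is expanded at most once. Each product of an equation and a variable determines the pair of claims that produced it, and occurs only once there. Hence the entries of $P$ and $Q$ lie in $\{0,\pm1\}$. The expansion needs only $S^{O(1)}$ edit distance computations on strings of length at most $w^2$. ∎

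### 3.2 The Filtering Problem

Fix $G$ and $t$. For real functions on $G$, let $\langle f,h\rangle=\mathbb E_{u\in G}f(u)h(u)$, with norm $\|\cdot\|$. A *kernel* is a function $K:G\times G\to[-1,1]$. It acts on functions by $(Kf)(u')=\mathbb E_uK(u,u')f(u)$. Its *columns* are the functions $K(\cdot,u')$.

We use $2S^2+1$ kernels. The first, $F$, is the indicator of far pairs. For a far pair $(u,u')$ with matrices $P,Q$ from Lemma 3.2, put
$$P^{ik}(u,u')=P_{ik},\qquad Q^{ik}(u',u)=Q_{ik}.$$
The kernels $P^{ik}$ and $Q^{ik}$ vanish on all other pairs. None of the kernels depends on a query.

Our first step is to find a few test functions that control all of them.

**Lemma 3.3.** *Let $m=S^{40}$. In time $g^{O(1)}$ one can find functions $\varphi_1,\dots,\varphi_m:G\to\{0,\pm1\}$ such that, with*
$$[f]^2=\frac1m\sum_j\langle\varphi_j,f\rangle^2,$$
*each of the kernels $K$ above satisfies $\|Kf\|\le2S\,([f]+S^{-10}\|f\|)$ for all $f$.*

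*Proof.* Let $\mathcal C$ be the multiset of all columns of all the kernels. For $\varphi\in\mathcal C$, put
$$a(\varphi)=\varphi\otimes\varphi-\mathbb E_{\psi\in\mathcal C}\,\psi\otimes\psi,$$
a function on $G\times G$ with the uniform measure. These functions have mean zero over $\mathcal C$ and mean squared norm at most $1$. So for every $A$, some $\varphi\in\mathcal C$ satisfies $\|A+a(\varphi)\|^2\le\|A\|^2+1$.

Choosing $\varphi_1,\dots,\varphi_m$ greedily therefore gives $\|\frac1m\sum_ja(\varphi_j)\|\le m^{-1/2}$. Taking the inner product with $f\otimes f$ yields
$$\mathbb E_{\psi\in\mathcal C}\langle\psi,f\rangle^2\le[f]^2+m^{-1/2}\|f\|^2 .$$
The number $\|Kf\|^2$ is the average of $\langle\psi,f\rangle^2$ over the columns of $K$. These columns form at least a $1/(4S^2)$ fraction of $\mathcal C$, and the lemma follows. ∎

Now fix a query $v$. For $\omega:G\to\mathbb R^S$, let $\omega_k$ be its $k$th coordinate function. Let $\|\omega\|^2=\mathbb E_u|\omega(u)|^2$, where $|\cdot|$ is the Euclidean norm. Write $(L\omega)_i$ for the function $u\mapsto(L(u,v)\omega(u))_i$. We measure how much $\omega$ violates the equations, as seen by the tests, through
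$$V(\omega)^2=\sum_i[(L\omega)_i]^2 .$$

**Definition 3.4.** Let $\theta=S^{-5}$ and $\alpha=S^{13}$. The *fit* of a function $h:G\to\mathbb R$ is the unique minimizer $\omega^h$ of
$$\|h-\omega_0\|^2+\theta\|\omega\|^2+\alpha V(\omega)^2 .$$
Its *residual* is $r^h=h-\omega_0^h$.

The next lemma is the core of the argument. It shows that a fit puts almost no net weight on far pairs, and that a fit is accurate at every element near $v$.

**Lemma 3.5.** *Let $\|h\|\le1$ and $\omega=\omega^h$.*

1. *$\|\omega_0\|^2+\theta\|\omega\|^2+\alpha V(\omega)^2=\langle h,\omega_0\rangle\le1$, and $\|r^h\|\le1$.*
2. *$\langle r^h,h'\rangle=\langle h,r^{h'}\rangle$ for all $h'$.*
3. *$|\langle\omega_0,F\omega_0\rangle|\le8/S$.*
4. *If $u$ is near $v$, then $r^h(u)^2\le\theta^2S\,|\omega(u)|^2$.*

*Proof.* At the minimum the derivative vanishes in every direction $\xi:G\to\mathbb R^S$. That is,
$$\langle h,\xi_0\rangle=\langle\omega_0,\xi_0\rangle+\theta\sum_k\langle\omega_k,\xi_k\rangle+\frac\alpha m\sum_{i,j}\langle\varphi_j,(L\omega)_i\rangle\langle\varphi_j,(L\xi)_i\rangle . \tag{3}$$

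Taking $\xi=\omega$ gives the equality in (1). It implies $\|\omega_0\|^2\le\langle h,\omega_0\rangle\le\|\omega_0\|$, so $\langle h,\omega_0\rangle\le1$. It also implies $\|r^h\|^2=\|h\|^2-2\langle h,\omega_0\rangle+\|\omega_0\|^2\le1$.

The right side of (3) is symmetric in $\omega$ and $\xi$. Taking $\xi=\omega^{h'}$ gives $\langle h,\omega_0^{h'}\rangle=\langle h',\omega_0^h\rangle$, which is part 2.

For part 3, apply identity (1) to each far pair with $z=\omega(u)$ and $z'=\omega(u')$, and average:
$$\langle\omega_0,F\omega_0\rangle=\sum_{i,k}\Big(\langle P^{ik}(L\omega)_i,\omega_k\rangle+\langle Q^{ik}(L\omega)_i,\omega_k\rangle\Big).$$
By part 1, $\|\omega\|\le S^{2.5}$ and $[(L\omega)_i]\le S^{-6.5}$. Also $\|(L\omega)_i\|\le S\|\omega\|\le S^{3.5}$. By Lemma 3.3, each of the $2S^2$ terms has absolute value at most
$$2S\,(S^{-6.5}+S^{-6.5})\,S^{2.5}=4S^{-3}.$$

For part 4, let $z$ be the solution from Lemma 3.2(1). Take $\xi$ equal to $z$ at $u$ and zero elsewhere. Then $L\xi$ vanishes identically, so (3) becomes
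$$r^h(u)=\theta\,\omega(u)^{\mathsf T}z .$$
Since $|z|^2\le S$, Cauchy–Schwarz completes the proof. ∎

We apply the fit to the test functions themselves. The *score* of $u\in G$ is
$$T(u)=\frac1m\sum_{j=1}^m\Big(r^{\varphi_j}(u)^2-\theta^2S\,|\omega^{\varphi_j}(u)|^2\Big).$$

**Lemma 3.6.** *Every set $C$ with $\{T\le0\}\subseteq C\subseteq\{T\le S^{-4}\}$ is a valid output for the query $v$.*

*Proof.* By Lemma 3.5(4), $C$ contains every element near $v$.

Let $h$ be the indicator function of $C$. The bound on $T$, together with $\|\omega^{\varphi_j}\|^2\le1/\theta$, gives
$$\mathbb E_u\Big(h(u)\cdot\frac1m\sum_jr^{\varphi_j}(u)^2\Big)\le S^{-4}+\theta S=2S^{-4}.$$
By Lemma 3.5(2) and Cauchy–Schwarz,
$$[r^h]^2=\frac1m\sum_j\langle r^{\varphi_j},h\rangle^2\le2S^{-4}.$$
Lemma 3.3 now gives $\|Fr^h\|\le2S(\sqrt2\,S^{-2}+S^{-10})\le5/S$. Since $F$ is symmetric and $\|h+\omega_0^h\|\le2$,
$$\langle h,Fh\rangle=\langle\omega^h_0,F\omega^h_0\rangle+\langle h+\omega^h_0,Fr^h\rangle\le\frac8S+\frac{10}S .$$
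The left side is the number of ordered far pairs in $C$, divided by $g^2$. ∎

It remains to compute the scores. Let $b_1,\dots,b_M$ list the constant function $1$, the functions $\varphi_j$, and the functions $u\mapsto\varphi_j(u)L_1(u)_{ik}$. Thus $M=S^{O(1)}$. These functions take values in $\{0,\pm1\}$ and do not depend on the query. We precompute all their inner products.

**Lemma 3.7.** *Given $v$ and $h\in\{1,\varphi_1,\dots,\varphi_m\}$, one can write $r^h$ and all coordinates of $\omega^h$ as rational linear combinations of $b_1,\dots,b_M$ in time $S^{O(1)}$. The coefficients have absolute value $S^{O(1)}$. The exponents do not depend on $c_1$.*

*Proof.* Write $\omega=\omega^h$, and abbreviate $L(u,v)$ to $L_u$. Let $\mathbf e$ be the unit vector of coordinate $0$. Put
$$\Lambda=\theta\,\mathrm{Id}+\mathbf e\mathbf e^{\mathsf T},\qquad \mu_j=\mathbb E_u\,\varphi_j(u)L_u\omega(u)\in\mathbb R^S .$$
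Applying (3) to directions supported on a single element gives
$$\omega(u)=\Lambda^{-1}\Big(h(u)\mathbf e-\frac\alpha m\sum_j\varphi_j(u)L_u^{\mathsf T}\mu_j\Big). \tag{4}$$
Since $L_u=L_1(u)+L_2(v)$, this is a linear combination of the listed functions. The bounds $|\mu_j|\le S\|\omega\|\le S^{3.5}$ and $\|\Lambda^{-1}\|\le S^5$ show that its coefficients are $S^{O(1)}$.

Substituting (4) into the definition of $\mu_j$ gives the linear system
$$\mu_j+\frac\alpha m\sum_{j'}\mathbb E_u\big(\varphi_j(u)\varphi_{j'}(u)L_u\Lambda^{-1}L_u^{\mathsf T}\big)\mu_{j'}=\mathbb E_u\big(\varphi_j(u)h(u)L_u\big)\Lambda^{-1}\mathbf e .$$
Its matrix is the identity plus a positive semidefinite matrix, so the solution is unique. Its entries are determined by $L_2(v)$ and the precomputed inner products. These are rationals with $O(\log g)\le S$ bits. Exact Gaussian elimination therefore takes time $S^{O(1)}$. ∎

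*Proof of Theorem 3.1.* By Lemma 3.7, for each query we can write
$$T(u)=\sum_{k,k'}a_{kk'}(v)\,b_k(u)b_{k'}(u)$$
in time $S^{O(1)}$, with $|a_{kk'}(v)|\le S^{O(1)}$. Round the coefficients to multiples of $1/(2S^4M^2)$. This changes $T$ by at most $S^{-4}/2$. After scaling, the coefficients are $O(\log S)$-bit integers.

Choose $c_1$ so large that the time per query spent so far, and also $M^{20}$, are at most $g/S$. For a batch of $g$ queries, all rounded scores are the entries of the product of a $g\times M^2$ matrix and an $M^2\times g$ matrix. This product takes time $\tilde O(g^2)$. Output the elements whose rounded score is at most $S^{-4}/2$. The output is valid by Lemma 3.6.

The preprocessing, and the padding of the last batch, take time $g^{O(1)}$. For small $c_2$ this is $O(\sqrt n)$. ∎

### 3.3 Reduction to the Filtering Problem

Let $R$ be the largest power of two with $R^{15}\le n^{c_3/\log\log n}$. Put
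$$w=R^{15},\qquad W=R^{20},\qquad \zeta=R^{-12}.$$
For large $n$ we have $S\ge\zeta^{-2}$ and $W\le n/R$. We will prove the time bound $\tilde O(n^2/R)$, which suffices for Theorem 1.1.

We approximate alignments by chains of windows, at the two scales $d=w$ and $d=W$.

**Definition 3.8.** Let $X,Y$ be strings such that $d$ divides $|Y|$ and $d/R$ divides $|X|$. The *$d$-blocks* of $Y$ are its consecutive pieces of length $d$. A *$d$-window* of $X$ is a substring $X_{(a,b]}$, together with its position, where $a,b$ are multiples of $d/R$ and $0\le b-a\le Rd$.

A *$d$-chain* assigns to the blocks, from left to right, non-overlapping windows in left-to-right order. Given weights on (block, window) pairs, the *weight* of a chain is the sum of the weights of its pairs plus the number of uncovered letters of $X$. Its *cost* is its weight when each pair is weighted by its edit distance.

There are $O(R^2(R|X|/d+1))$ windows. A minimum-weight chain is a shortest path in an acyclic graph with that many edges per block.

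**Lemma 3.9.** *Every chain has cost at least $\mathrm{ed}(X,Y)$. Some chain has cost at most $\mathrm{ed}(X,Y)+2(|X|+|Y|)/R$.*

*Proof.* The first statement is subadditivity. For the second, cut $X$ at the points to which an optimal alignment maps the block boundaries of $Y$. Round these points down to multiples of $d/R$. This adds at most $2d/R$ per block, or $2|Y|/R$ in total.

Next, replace each piece of length $k>Rd$ by an empty window. Its contribution changes from at least $k-d$ to $k+d$. There are at most $|X|/(Rd)$ such pieces, so this adds at most $2|X|/R$. ∎

After a failed check we will discard windows close to the offending one. Scanning its whole group would be too slow, so we scan only its neighbors in a sparse graph.

**Lemma 3.10.** *For a group $G$ and a threshold $t$, one can compute in time $g^{O(1)}$ a graph $\Gamma$ on $G$ with $O(g/\zeta^2)$ edges, none joining a far pair. Every independent set of $\Gamma$ that lies in a valid output $C_v$ has at most $6\zeta g$ elements.*

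*Proof.* Let $N$ join all pairs of distinct elements that are not far, and let $\Gamma$ be its sparsifier. Let $I\subseteq C_v$ be independent in $\Gamma$. Let $D\le g|I|$ be the sum of the $N$-degrees in $I$, and let $E$ be the number of $N$-edges inside $I$.

Apply $\Delta_N\preceq\Delta_\Gamma$ to singletons, and $\Delta_\Gamma\preceq(1+\zeta)\Delta_N$ to the indicator of $I$. With weighted degrees in $\Gamma$, this gives
$$D\le\sum_{u\in I}\deg_\Gamma(u)=1_I^{\mathsf T}\Delta_\Gamma1_I\le(1+\zeta)(D-2E).$$
Hence $2E\le\zeta g|I|$. Counting the ordered pairs in $I$,
$$|I|^2\le|I|+2E+18g^2/S\le2\zeta g|I|+18\zeta^2g^2 .$$
It follows that $|I|\le6\zeta g$. ∎

> **Algorithm 1: Deterministic Approximation of Edit Distance**
>
> 1. If $\mathrm{ed}(x,y)\le37n/(\varepsilon R)$, return an optimal alignment using [LV88]. Otherwise drop fewer than $W$ letters from the end of each string, obtaining $x',y'$ with lengths divisible by $W$.
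> 2. Partition the $w$-windows of $x'$ into groups of equal length, padding the last group of each length with copies. For each group and each threshold $t\in\{0,w/R,2w/R,\dots,Rw\}$, compute $\Gamma$ and solve the Filtering Problem with the $w$-blocks of $y'$ as queries.
> 3. Call a triple $(v,u,t)$ *live* if $u$ belongs to the output for $v$ at threshold $t$. Maintain $\lambda(v,u)$, the least $t$ for which $(v,u,t)$ is live.
> 4. For each $W$-block $Y$ of $y'$ and each $W$-window $X$ of $x'$, repeat the following *round*.
>    - (a) Find a $w$-chain for $X,Y$ of minimum $\lambda$-weight, and compute the edit distance of each of its pairs.
>    - (b) If every pair satisfies $\mathrm{ed}(u,v)\le(3+2\varepsilon)\lambda(v,u)$, record the cost of the chain as $\mathrm{est}(Y,X)$ and move on to the next pair $Y,X$.
>    - (c) Otherwise choose one violating pair, let $t=\lambda(v,u)$, and call $(v,u,t)$ a *failure*. Kill it. Also kill $(v,u',t)$ for every neighbor $u'$ of $u$ in the graph $\Gamma$ of its group at threshold $t$.
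> 5. Find a $W$-chain for $x',y'$ of minimum est-weight. Align each of its pairs optimally, and handle the uncovered and dropped letters by insertions and deletions.

Note that the $w$-windows of a $W$-window are $w$-windows of $x'$. A killed triple stays dead for the rest of the algorithm.

**Lemma 3.11.** *A triple $(v,u,t)$ with $\mathrm{ed}(u,v)\le t$ is always live. For a fixed block $v$, group and threshold, there are at most $6\zeta g$ failures.*

*Proof.* The first statement holds initially by Theorem 3.1. At a failure we have $\mathrm{ed}(u,v)>(3+2\varepsilon)t\ge t$. A neighbor $u'$ of $u$ satisfies $\mathrm{ed}(u,u')\le2(1+\varepsilon)t$, so $\mathrm{ed}(u',v)>t$. Thus no triple of the stated kind is ever killed.

A triple must be live in order to fail. So the failures for a fixed block, group and threshold are distinct elements of $C_v$, and no two are adjacent in $\Gamma$. Lemma 3.10 bounds their number. ∎

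*Proof of Theorem 1.1.* We first bound the number of edits. Every block $v$ and window $u$ satisfy $\mathrm{ed}(u,v)\le Rw$. By Lemma 3.11, $\lambda(v,u)$ is therefore always defined, and
$$\lambda(v,u)\le\mathrm{ed}(u,v)+w/R .$$
A chain accepted in step 4(b) has cost at most $3+2\varepsilon$ times its $\lambda$-weight. That weight is minimal, and the chain has $W/w$ pairs. Lemma 3.9 gives
$$\mathrm{ed}(X,Y)\le\mathrm{est}(Y,X)\le(3+2\varepsilon)\Big(\mathrm{ed}(X,Y)+\frac{3(|X|+W)}R\Big).$$

Sum this bound along the $W$-chain from Lemma 3.9. The chain in step 5 then has est-weight at most $(3+2\varepsilon)(\mathrm{ed}(x',y')+5n/R)$, and its cost is no larger. Fewer than $2W\le2n/R$ letters were dropped. The number of edits is therefore at most
$$(3+2\varepsilon)\Big(\mathrm{ed}(x,y)+\frac{7n}R\Big)+\frac{2n}R\le(3+2\varepsilon)\,\mathrm{ed}(x,y)+\frac{37n}R .$$
After step 1 we have $37n/R<\varepsilon\,\mathrm{ed}(x,y)$. The approximation factor is thus at most $3+3\varepsilon\le3+1/\log n$.

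We next bound the time. Step 1 takes $\tilde O(n^2/R^2)$. There are at most $n/w$ short blocks, $O(R^3n/w)$ short windows and $O(R^2)$ thresholds. Hence the number of triples, including padding, is
$$Z=O(R^5n^2/w^2).$$
Step 2 takes time $\tilde O(Z)+O(R^5n^{1.5})$, once $c_2$ is small enough that Lemma 3.10 also costs $O(\sqrt n)$. Maintaining $\lambda$ takes $O(Z)$ in total, since its values only increase.

For each block, group and threshold, each adjacency list of $\Gamma$ is scanned at most once. All scans together take time
$$O(Z/\zeta^2)=O(R^{29}n^2/w^2)=O(n^2/R).$$

In one round, finding the chain takes time $O(R^4(W/w)^2)=O(R^{14})$. Checking its $R^5$ pairs by dynamic programming takes $O(R^6w^2)$. There is one accepting round for each of the $O(R^3n^2/W^2)$ pairs $Y,X$. By Lemma 3.11 there are $O(\zeta Z)$ other rounds. Both counts are $O(n^2/(R^7w^2))$, so all rounds together take time $O(n^2/R)$.

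Step 5 takes $O(R^3n^2/W^2+nW)$. The total is $\tilde O(n^2/R)$, and $R=n^{\Omega(1/\log\log n)}$. ∎

## 4 Edit Distance Between Pseudorandom Strings

If $x$ is pseudorandom, its windows can be arranged in groups whose elements are pairwise far. For such groups we can test many windows with a single inner product.

**Lemma 4.1.** *Suppose that all pairs of distinct elements of $G$ are far. For each query, one can output $O(g/S^{1/4})$ elements of $G$ that include every element near it. The time is $O(\sqrt n)$, plus $\tilde O(g/S^{1/4})$ per query.*

*Proof.* Let $\omega$ be the fit of the constant function $1$. By the hypothesis,
$$\langle\omega_0,F\omega_0\rangle=\langle1,\omega_0\rangle^2-\|\omega_0\|^2/g .$$
Parts 1 and 3 of Lemma 3.5 now give
$$\|\omega_0\|^4\le\langle1,\omega_0\rangle^2\le 8/S+1/g\le9/S .$$

Define the nonnegative function
$$U(u)=2\,\omega_0(u)^2+2\theta^2S\,|\omega(u)|^2 .$$
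Its mean is at most $6/\sqrt S+2\theta S\le8/\sqrt S$. If $u$ is near the query, then Lemma 3.5(4) gives $1=(\omega_0(u)+r^1(u))^2\le U(u)$.

Partition $G$ into $N=g/S^{1/4}$ cells of equal size. By Lemma 3.7, the sum of $U$ over a cell is a linear combination of the cell sums of the products $b_kb_{k'}$. These sums are precomputed. After rounding the coefficients, one product of an $N\times M^2$ matrix and an $M^2\times N$ matrix gives all cell sums of $U$ for $N$ queries, to within $1/4$.

Output the cells whose computed sum is at least $3/4$. These include every cell containing a near element. Each has true sum at least $1/2$, so there are at most $16g/\sqrt S$ of them. ∎

*Proof of Theorem 1.2.* Let $w$ be the power of two with $B<w\le2B$, and let $t=\lfloor pB/10\rfloor$. For $c=c_3/2$, this $w$ is in the range allowed in Section 3. Let $k=\mathrm{ed}(x,y)$. If $k\le w$, we find an optimal alignment using [LV88], so assume $k>w$.

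Consider disjoint substrings $u,u'$ of $x$ of length $w$. An optimal alignment maps the first $B$ letters of $u$ to a prefix of $u'$ whose length differs from $B$ by at most $\mathrm{ed}(u,u')$. So their $B$-letter prefixes are within distance $2\,\mathrm{ed}(u,u')$. Pseudorandomness gives $\mathrm{ed}(u,u')\ge pB/2>4t$. Thus $u,u'$ are far.

Cut $y$ into blocks of length $w$, ignoring an incomplete last block. Form groups from the length-$w$ substrings of $x$ whose starting positions are congruent modulo $w$. Apply Lemma 4.1 to each group, and check its outputs by dynamic programming. Check the fewer than $wg$ leftover substrings directly. This lists all pairs $(v,a)$ with $\mathrm{ed}(v,x_{(a,a+w]})\le t$, in time
$$\tilde O\big(n^2w/S^{1/4}+n^{1.5}w^2\big).$$
This is $O(n^{2-\delta})$ for a constant $\delta>0$, since $S\ge n^{c_2}$ and $w=n^{o(1)}$.

Two substrings listed for the same block are within distance $2t$, so they overlap. Hence each block has at most $w$ listed positions. For each listed pair $(v,a)$, *allow* all pairs of equal letters between $v$ and the next $2w$ positions of $x$ after $a$. There are $O(nw^2)$ allowed pairs. We find a largest non-crossing set of them in time $\tilde O(nw^2)$, by the increasing-subsequence method of [HS77]. We then insert or delete all unmatched letters.

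To bound the number of edits, fix an optimal alignment. It matches at least $\max(|x|,|y|)-k$ pairs of equal letters. Suppose it aligns a block $v$ with $x_{(a,b]}$ at cost $d$. If $2d\le t$ and $a+w\le|x|$, then $(v,a)$ is listed and $b-a\le2w$. In that case all the matches of $v$ are allowed.

A block with $2d>t$ has $d>pB/20$, so these blocks contain at most $20kw/(pB)\le40k/p$ letters. Blocks with $a+w>|x|$ account for at most $w$ matches, as does the incomplete last block. The algorithm therefore uses at most
$$2(k+40k/p+2w)=O(k/p)$$
edits. ∎

## 5 Conclusion

We have shown that a constant-factor approximation of edit distance can save an almost polynomial factor without randomness. Two questions remain.

- Can the system of Lemma 3.2 be given size polynomial in $w$ and $\log n$, perhaps with "far" meaning a larger constant multiple of $t$? Subsections 3.2 and 3.3 use only the properties stated in that lemma. Such a system would allow $w=n^{\Omega(1)}$ and give a deterministic constant-factor approximation in truly subquadratic time.
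- Can a comparable saving be obtained without fast matrix multiplication? Our constants are far too weak for practical use, and a combinatorial solution to the Filtering Problem would be of independent interest.
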